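\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gr}{\operatorname{Gr}^W}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\pH}{{}^{\mathrm p}H}

\title{Totally Degenerate Curves and the Homology of Congruence Subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Euler characteristic forces the level $\ell$ congruence subgroup of $\Out(F_n)$ to have an amount of rational homology proportional to its index. We locate this homology. For every $n\geq2$, the $k$th Betti number divided by the index tends to $|\chi(\Out(F_n))|$ as $\ell\to\infty$ if $k=2n-3$, and to zero otherwise. The proof uses the weight filtration near the totally degenerate curves in $\overline M_n$. As an application, we find the asymptotic dimension of the first homology of the hairy Lie graph complex in every rank $n\geq 2$.
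\end{abstract}

\section{Introduction}
The stable rational homology of $\Out(F_n)$ is trivial \cite{Gal}, but there must be a great deal of unstable homology. Borinsky and Vogtmann \cite{BV} proved that the rational Euler characteristic $\chi_n=\chi(\Out(F_n))$ is negative for all $n\geq2$, and that $|\chi_n|$ grows faster than exponentially. The first values of $|\chi_n|$ are $\frac1{24},\frac1{48},\frac{161}{5760}$. Let
$$\Gamma(\ell)=\ker\bigl(\Out(F_n)\to\GL_n(\Z/\ell)\bigr),\qquad I_\ell=[\Out(F_n):\Gamma(\ell)].$$
Since $\chi(\Gamma(\ell))=I_\ell\chi_n$, the total Betti number of $\Gamma(\ell)$ is comparable to $I_\ell$. The Euler characteristic does not tell us in which degrees this homology lies. We settle this by showing that, for every $n\geq2$,
$$\lim_{\ell\to\infty}\frac{\dim H_k(\Gamma(\ell);\Q)}{I_\ell}=\begin{cases}|\chi_n|&k=2n-3,\\0&k\neq2n-3.\end{cases}$$
This is Theorem~\ref{main}. Recall that $2n-3$ is the virtual cohomological dimension of $\Out(F_n)$ \cite{CV}.

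The closest earlier result is due to Gaboriau and No\^us \cite{GN}. They prove that the $\ell^2$-Betti number of $\Out(F_n)$ in degree $2n-3$ is positive. By L\"uck's theorem \cite{Luck}, this gives linear growth of the top homology along towers of finite index normal subgroups with trivial intersection. The groups $\Gamma(\ell)$ all contain the Torelli subgroup, so for $n\geq3$ L\"uck's theorem does not relate their homology to the $\ell^2$-Betti numbers of $\Out(F_n)$.

There is a parallel problem in which the group is fixed and the coefficients grow. Let $H=H_1(F_n;\Q)$. Conant, Kassabov and Vogtmann \cite{CKV,CKV2} reduce the computation of the abelianization of the Lie algebra of symplectic derivations to that of the first hairy graph homology. They identify the part with rank $n$ and $s$ hairs, labeled by $\Q^m$, with $H^{2n-3}(\Out(F_n);\mathcal P_s)$, where $\mathcal P_s=S^s(H^*\otimes\Q^m)$. For $n=2$ they compute this group using modular forms. In Theorem~\ref{hairy} we show that for all $m\geq n\geq2$
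$$\frac{\dim H^{2n-3}(\Out(F_n);\mathcal P_s)}{\dim\mathcal P_s}=|\chi_n|+(-1)^{n+s}\frac{(n-1)^{n-1}}{2^n\,(n+1)!}+O(1/s).$$

Our method is to look near the stable curves of genus $n$ whose components are all rational. Hainaut and Petersen \cite{HP} showed that the corresponding region of moduli space is a classifying space for the handlebody group, and the bottom weight part of the cohomology of that group is $H^*(\Out(F_n);\Q)$ \cite{BBW}. We use a large local system and look at high weights instead. A cocycle of Kostant \cite{Kos} produces a second approximate copy of the twisted cohomology of $\Gamma(\ell)$, shifted up by $n$ degrees. The Torelli map contracts the totally degenerate curves to a point, and this forces almost all classes of high weight to have degree at least $3n-3$. The difference of these two numbers is $2n-3$. For locally symmetric varieties, the use of weights to constrain the cohomology at a cusp goes back to Looijenga and Rapoport \cite{LR}.

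Section~2 sets up the geometry. Section~3 contains the main estimate, which concerns cohomology with coefficients in a symmetric power of $H$. In Section~4 we remove the coefficients, and in Section~5 we treat hairy graph homology.

Two questions are left open.

\medskip
{\bf Question:} Does the limit formula above hold with coefficients in a finite field?

\medskip
{\bf Question:} For $k<2n-3$, what is the true order of growth of $\dim H_k(\Gamma(\ell);\Q)$?

\section{The spine and the totally degenerate curves}
Fix $n\geq2$ and a prime $p>2n+1$, and put $d=3n-3$. In Sections 2 and 3, $\ell=p^r$ with $r\geq1$.

By a \emph{graph} we mean a finite connected graph of rank $n$ whose vertices have valence at least three. Separating edges are allowed. Let $K$ be the spine of Outer space. Its vertices are marked graphs, and its $a$-simplices are chains $G_0\to\cdots\to G_a$ of nontrivial forest collapses. It is contractible of dimension $2n-3$, and $\Out(F_n)$ acts on it properly and cocompactly \cite{CV}. An automorphism of a graph $G$ which is trivial on $H^1(G;\Z/\ell)$ is trivial on $H^1(G;\Z)$, and hence is the identity. So $\Gamma(\ell)$ acts freely on $K$.

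\begin{definition}\hspace{1em}
\begin{enumerate}
\item A \emph{level graph} is a graph $G$ with a basis of $H^1(G;\Z/\ell)$ which lifts to a basis of $H^1(G;\Z)$. The level graphs are the vertices of $K/\Gamma(\ell)$.
\item Let $X$ be the moduli space of smooth genus $n$ curves $\Sigma$ with an isotropic embedding $(\Z/\ell)^n\to H^1(\Sigma;\Z/\ell)$.
\item Let $\overline X$ be the normalization in $X$ of the coarse moduli space $\overline M_n$ of stable curves, and let $j\colon X\to\overline X$ be the inclusion.
\end{enumerate}
\end{definition}

An automorphism of $\Sigma$ fixing the embedding acts unipotently on $H^1(\Sigma;\Z/p)$. Its order is therefore a power of $p$, and it is trivial because $p>2n+1$. Thus $X$ is a smooth variety of dimension $d$ with a universal curve. The map $j$ is affine, since $\overline X\setminus X$ is the support of an effective Cartier divisor.

A stable curve $\Sigma$ is \emph{totally degenerate} if its dual graph $G$ has rank $n$. Let $B$ be a small polydisc carrying the universal deformation $\Sigma_t$ of such a curve. Among its coordinates are the smoothing parameters $q_e$ of the nodes, indexed by the edges $e\in E(G)$. Let $B^\circ$ be the set where no $q_e$ vanishes. The group $H^1(G;\Z)=H^1(\Sigma;\Z)$ embeds in each $H^1(\Sigma_t;\Z)$. Its image is a Lagrangian summand if $t\in B^\circ$, and is everything if $\Sigma_t$ is totally degenerate. A level structure on $G$ therefore gives a map $B^\circ\to X$, which extends to a map $B\to\overline X$.

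\begin{definition}\hspace{1em}
\begin{enumerate}
\item Let $D\subset\overline X$ be the set of images of the centers of these polydiscs.
\item For a level graph $G$, let $D_G=\prod_vM_{0,|v|}$ and $\overline D_G=\prod_v\overline M_{0,|v|}$, where $|v|$ is the valence of the vertex $v$. Let $\epsilon_G\colon\overline D_G\to D$ be the gluing map.
\end{enumerate}
\end{definition}

\begin{prop}\label{geometry}\hspace{1em}
\begin{enumerate}
\item The maps $B\to\overline X$ are charts, and $D\cap B$ is the totally degenerate locus of $B$. The variety $D$ is the disjoint union of the strata $D_G$.
\item There is a resolution $\Q_D\to\mathcal C^0\to\mathcal C^1\to\cdots$, where $\mathcal C^a$ is the sum of the sheaves $(\epsilon_{G_0})_*\Q$ over the $a$-simplices $G_0\to\cdots\to G_a$ of $K/\Gamma(\ell)$.
\item There are a projective morphism $\pi\colon\overline X\to Y$ and a point $c\in Y$ such that $\pi j$ is quasi-finite and $D=\pi^{-1}(c)$.
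\end{enumerate}
\end{prop}
\begin{proof}
Normalize $B$ in the covering of $B^\circ$ induced by $X$. Over a neighborhood of $[\Sigma]$, the space $\overline X$ is the quotient of this normalization by $\Aut(\Sigma)$. Each level structure on $G$ gives a component isomorphic to $B$. An automorphism preserving this component is trivial on $H^1(G;\Z/\ell)$. It then fixes every branch of every node, so it is the identity. A totally degenerate point of a component lies over $D$ exactly when the component is one of these. This proves (1). It also shows that $D$ is open and closed in the set $D'\subset\overline X$ of all points lying over totally degenerate curves.

For (2), the differential is the alternating sum of the restriction maps. Let $z\in D_G$. Since level graphs have no automorphisms, the points of $\epsilon_{G_0}^{-1}(z)$ correspond to the forests in $G$ whose collapse is $G_0$. So the stalk $\mathcal C^\bullet_z$ is the simplicial cochain complex of the poset of forests in $G$. This poset is contractible, because it contains the empty forest.

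By (2), $H^0(D)=H^0(K/\Gamma(\ell))$, so $D$ is a connected component of $D'$. The Torelli map extends to a morphism from $\overline M_n$ to the Satake compactification $A_n\sqcup\dots\sqcup A_0$, sending a stable curve to the Jacobian of its normalization \cite{Nam}. The induced map on $\overline X$ is quasi-finite on $X$ by Torelli's theorem, and its fiber over the point $A_0$ is $D'$. Take $\pi$ to be the first map in its Stein factorization.
\end{proof}

We will use Saito's theory of mixed Hodge modules \cite{Sai1,Sai2}. All functors on sheaves are derived, and $\pH^i$ denotes perverse cohomology. We need the following standard facts.

\begin{enumerate}
\item[(H1)] A pure Hodge module $Q$ of weight $u$ is semisimple, and is a direct sum of intersection complexes. The stalk cohomology $H^m(Q_z)$ vanishes for $m>0$ and has weights at most $u+m$.
\item[(H2)] If $\pi$ is projective and $Q$ is pure of weight $u$, then $\pi_*Q\cong\bigoplus_i\pH^i(\pi_*Q)[-i]$, and $\pH^i(\pi_*Q)$ is pure of weight $u+i$.
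\item[(H3)] If $f$ is quasi-finite and $Q$ is perverse, then $\pH^i(f_*Q)=0$ for $i<0$. If $f$ is also affine, then $f_*Q$ is perverse \cite[2.2.5, 4.1.3]{BBD}.
\item[(H4)] Let $\mathbb V$ be a polarizable variation of Hodge structure on the complement of a normal crossing divisor, with unipotent local monodromy, and let $j$ be the inclusion of the complement. Let $E$ be the set of branches through a point $z$, and let $V_z$ be the limit mixed Hodge structure. Then $H^*((j_*\mathbb V)_z)$, with its weight filtration, is the cohomology of the Koszul complex $\bigoplus_bV_z(-b)\otimes\bigwedge^b(\Q^E)^*$ of the logarithms of the monodromies \cite[\S3]{Sai2}.
\end{enumerate}

The resolution in Proposition~\ref{geometry} lies in the heart of the constructible $t$-structure on complexes of mixed Hodge modules \cite[4.6]{Sai2}. Tensoring it with any such complex $\F$ on $\overline X$ gives a spectral sequence of mixed Hodge structures
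\begin{equation}\label{descent}
E_1^{a,q}=\bigoplus_{G_0\to\cdots\to G_a}H^q(\overline D_{G_0};\F)\ \Longrightarrow\ H^{a+q}(D;\F).
\end{equation}
Here and below we omit pullbacks from the notation.

\section{Classes of high weight}
In this section we estimate the part of $H^*(D;\F)$ of high weight, for a particular complex $\F$, first from above and then from below.

\begin{definition}Let $N\geq1$.
\begin{enumerate}
\item Let $\mathbb V$ be the variation of Hodge structure on $X$ with fiber $S^NH^1(\Sigma;\Q)$, and let $\F=j_*\mathbb V$.
\item For a mixed Hodge structure $M$, let $M_{\geq w}=M/W_{w-1}M$. This is an exact functor of $M$.
\item A number is \emph{small} if it is $O(N^{n-2})$, and a vector space is small if its dimension is. In this section, implied constants never depend on $N$, on $\ell$, or on the choice of a point of $\overline X$.
\end{enumerate}
\end{definition}

Let $z$ be a point of a chart $B$, and let $G_z$ be the dual graph of $\Sigma_z$, which may have rank less than $n$. The limit mixed Hodge structure on $H^1$ at $z$ has weights $0,1,2$. Its graded pieces are $H^1(G_z)$, the first cohomology of the normalization of $\Sigma_z$, and $H_1(G_z)$. The space $V_z$ in (H4) is its $N$th symmetric power.

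\begin{lemma}\label{away}
Fix $t\geq0$. If $z\in B\setminus D$, then $H^*(\F_z)_{\geq2N-t}$ is small.
\end{lemma}
\begin{proof}
By (H4), it is enough to count the monomials in $V_z$ of weight at least $2N-t-2d$. Such a monomial has at most $t+2d$ factors of weight less than $2$. The other factors come from $H_1(G_z)$, which has dimension at most $n-1$.
\end{proof}

By (H3), $P=\F[d]$ is a mixed Hodge module. Write $\Gr_uP=P'_u\oplus P''_u$, where $P'_u$ is the sum of the simple summands supported in $D$, and $P''_u$ is the sum of the others.

\begin{lemma}\label{constituents}
The total stalk cohomology of $\bigoplus_{u\geq2N}P''_u$ is small at every point of $D$.
\end{lemma}
\begin{proof}
Work in a chart $B$. For a set $J$ of edges, let $B_J$ be the stratum on which $q_e=0$ exactly for $e\in J$. The perverse sheaf $P$ is constructible for this stratification, so its subquotients are too. Thus
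$$\Gr_uP|_B=\bigoplus_J\mathrm{IC}(\overline B_J,L_{J,u})$$
for some local systems $L_{J,u}$, and $P''_u$ is the sum of the terms with $B_J\not\subset D$. The total stalk cohomology of $\mathrm{IC}(\overline B_J,L)$ has dimension at most $C\rk L$, where $C$ depends only on $d$. Indeed, this complex is built from $L$ by at most $d$ direct images and truncations. Each direct image is computed on links drawn from a fixed finite list of triangulated spaces, so it multiplies the bound on stalks by a constant.

Put $r_J(t)=\sum_{u\geq2N-t}\rk L_{J,u}$. We show by induction on $|J|$ that, if $B_J\not\subset D$, then $r_J(t)$ is small for each fixed $t$.

Let $z\in B_J$ and $\delta=\dim B_J$. The weight filtration of $P$ gives a spectral sequence of mixed Hodge structures from $\bigoplus_uH^*((\Gr_uP)_z)$ to $H^*(P_z)$. Apply the functor $(-)_{\geq2N-t-d}$ to it. The fiber of $L_{J,u}$ lies in total degree $-\delta$ and is pure of weight $u-\delta$. So the first page has dimension at least $r_J(t)$ in total degree $-\delta$. In the other degrees it involves only sets $J'\subsetneq J$, and by (H1) only weights $u\geq2N-t-d$. What lies in degree $-\delta$ must either survive or cancel against an adjacent degree. Hence
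$$r_J(t)\leq\dim H^*(P_z)_{\geq2N-t-d}+C\sum_{J'\subsetneq J}r_{J'}(t+d).$$
Since $D$ is closed, none of these $B_{J'}$ lies in $D$. The right side is small by Lemma~\ref{away} and induction.
\end{proof}

\begin{prop}\label{upper}
If $q<d$, then $\dim H^q(D;\F)_{\geq2N}=O(N^{n-2}I_\ell)$.
\end{prop}
\begin{proof}
By proper base change, $H^q(D;\F)=H^{q-d}((\pi_*P)_c)$. Since $\pi j$ is quasi-finite, (H3) gives $\pH^i(\pi_*P)=0$ for $i<0$. So $H^q(D;\F)$ is an iterated extension of subquotients of the groups
$$H^{q-d-i}(Q_c),\qquad i\geq0,$$
where $Q$ runs over the composition factors of $\pH^i(\pi_*P)$. The degree $q-d-i$ is negative. Therefore the factors supported at $c$ contribute nothing.

Counted with multiplicity, the composition factors of $\pH^i(\pi_*P)$ are among those of $\bigoplus_u\pH^i(\pi_*\Gr_uP)$. Those coming from $P'_u$ are supported at $c$. By (H1) and (H2), those coming from $P''_u$ contribute only weights at most
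$$(u+i)+(q-d-i)<u.$$
We may thus ignore all $u<2N$. By (H2) and semisimplicity, the groups $H^{q-d-i}(Q_c)$ belonging to all the factors $Q$ of all the $\pH^i(\pi_*P''_u)$ add up to $H^{q-d}(D;P''_u)$. Hence
$$\dim H^q(D;\F)_{\geq2N}\leq\dim H^{q-d}\Bigl(D;\bigoplus_{u\geq2N}P''_u\Bigr).$$
There are $O(I_\ell)$ strata $D_G$, and as varieties they come from a fixed finite list. The compactly supported cohomology of one of them with coefficients in a local system $L$ has dimension $O(\rk L)$. Lemma~\ref{constituents} now completes the proof.
\end{proof}

We turn to the construction of classes of weight $w=2N+2n$. Fix a level graph $G$, and put $U=H^1(G;\Q)$. The level structure orients the lattice $H^1(G;\Z)$, so it determines a determinant function on $U$. Let $\mathfrak n$ be the space of symmetric maps $\nu\colon U^*\to U$. As an additive group it acts on $U\oplus U^*$ by $(y,\xi)\mapsto(y+\nu(\xi),\xi)$, and hence on $V=S^N(U\oplus U^*)$.

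Let $R$ be the ring of polynomial functions of $\xi\in U^*$, so that $V^*$ is the degree $N$ part of $R[y]$. The cohomology $H^*(\mathfrak n;V)$ is computed by a Koszul complex. Its dual is the part of $R[y]\otimes\bigwedge\mathfrak n$ of polynomial degree $N$, with differential
$$f\otimes\nu_0\wedge\dots\wedge\nu_b\longmapsto\sum_i(-1)^i\,\partial_{\nu_i(\xi)}f\otimes\nu_0\wedge\dots\wedge\widehat{\nu_i}\wedge\dots\wedge\nu_b$$
up to sign. The derivatives are taken in the variable $y$.

\begin{definition}
Define $\kappa\colon R[y]\otimes\bigwedge^n\mathfrak n\to R$ by
$$\kappa(f\otimes\nu_1\wedge\dots\wedge\nu_n)=f|_{y=0}\cdot\det\bigl(\nu_1(\xi),\dots,\nu_n(\xi)\bigr).$$
\end{definition}

By Cramer's rule $\kappa$ vanishes on boundaries. It raises the polynomial degree by $n$, so its transpose gives a map $S^{N+n}U^*\to H^n(\mathfrak n;V)$. The image is one of Kostant's components, although we will not need this.

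Let $T_G$ be the pullback to $\overline D_G$ of the real oriented blowup of $\overline X$ along its boundary. This is a manifold with corners, whose interior is a torus bundle over $D_G$. The local system $\mathbb V$ extends to the blowup, and
$$H^*(\overline D_G;\F)=H^*(T_G;\mathbb V)=H^*(D_G;\F).$$
Over $T_G$, the local system $H^1(\Sigma;\Q)$ contains the constant Lagrangian $U$. Its Lagrangian complements form a flat principal $\mathfrak n$-bundle, and $\mathbb V$ is associated to this bundle by the representation $V$. We obtain a map
$$\alpha_G\colon S^{N+n}H_1(G;\Q)\longrightarrow H^n(\mathfrak n;V)\longrightarrow H^n(\overline D_G;\F).$$
A forest collapse $G\to G'$ gives a map $T_G\to T_{G'}$ which respects $U$, the determinant and the principal bundle. So the maps $\alpha_G$ commute with the restriction maps in (\ref{descent}).

\begin{lemma}\label{koszul}
Let $z\in D_G$ and $n-d\leq s\leq n$. Then $\Gr_{2N+2s}H^b(\F_z)$ is small unless $s=b=n$. The group $H^n(\F_z)$ has weights at most $w$, and the map $S^{N+n}H_1(G;\Q)\to\Gr_wH^n(\F_z)$ induced by $\alpha_G$ has small kernel and cokernel.
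\end{lemma}
\begin{proof}
Orient the edges, and let $\bar e\in U$ be the class of the cochain dual to the edge $e$. By the Picard--Lefschetz formula, the logarithm of the monodromy about $q_e=0$ is, up to sign, the element $\nu_e\in\mathfrak n$ with $\nu_e(\xi)=\bar e(\xi)\,\bar e$. So the dual of the complex in (H4) is the part of $R[y]\otimes\bigwedge\Q^{E(G)}$ of polynomial degree $N$. Here $U$ has weight $0$ and $U^*$ has weight $2$. In particular $H^b(\F_z)$ has even weights, which are at most $2N+2b$.

The graded piece of weight $2N+2s$ is dual to the degree $N$ part of the subcomplex $C^{(s)}$ spanned by the terms with
$$(\text{exterior degree})-(\text{degree in }y)=s.$$
This is a bounded complex of finitely generated graded $R$-modules, which does not depend on $N$ or $\ell$.

The classes $\bar e$ span $U$, so over the fraction field of $R$ the vectors $\bar e(\xi)\,\bar e$ also span. After a change of basis over this field, $R[y]\otimes\bigwedge\Q^{E(G)}$ becomes the Koszul complex of the operators
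$$\partial/\partial y_1,\ \dots,\ \partial/\partial y_n,\ 0,\ \dots,\ 0.$$
Its homology is spanned by the products of the first $n$ exterior generators with arbitrary monomials in the remaining ones. These have degree $0$ in $y$ and exterior degree at least $n$.

It follows that, for $s\leq n$, the module $H_b(C^{(s)})$ is torsion unless $s=b=n$, and that $\kappa\colon H_n(C^{(n)})\to R$ has torsion kernel and cokernel. A finitely generated graded torsion $R$-module has Hilbert function $O(N^{n-2})$. Only finitely many graphs and values of $s$ occur, so the constant is uniform.
\end{proof}

\begin{lemma}\label{stratum}
The group $\Gr_wH^q(\overline D_G;\F)$ is small for $q\neq n$. The group $H^n(\overline D_G;\F)$ has weights at most $w$, and the map $S^{N+n}H_1(G;\Q)\to\Gr_wH^n(\overline D_G;\F)$ induced by $\alpha_G$ has small kernel and cokernel.
\end{lemma}
\begin{proof}
The cohomology sheaves $\mathcal H^b$ of $\F|_{D_G}$ are admissible variations of mixed Hodge structure. There is a spectral sequence of mixed Hodge structures
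$$H^a(D_G;\mathcal H^b)\Longrightarrow H^{a+b}(D_G;\F)=H^{a+b}(\overline D_G;\F).$$
The monodromy along $D_G$ fixes the edges and acts on $V$ through $\mathfrak n$, so it is trivial on the weight graded pieces. Thus $\Gr_{2N+2s}\mathcal H^b$ is a constant variation of Tate type, and it vanishes unless $s\leq b$. The weights of $H^a(D_G;\Q)$ lie between $a$ and $2a$, and this group vanishes for $a>d$. This shows that $H^n(\overline D_G;\F)$ has weights at most $w$.

It also shows that $\Gr_wH^a(D_G;\mathcal H^b)$ involves only the pieces with $n-d\leq s\leq n-a/2$. By Lemma~\ref{koszul}, it is small unless $(a,b)=(0,n)$. Hence $\Gr_wH^q(\overline D_G;\F)$ is small for $q\neq n$, and the restriction $\Gr_wH^n(\overline D_G;\F)\to\Gr_wH^n(\F_z)$ has small kernel. The last claim now follows from the last claim of Lemma~\ref{koszul}.
\end{proof}

We can now compare the two estimates.

\begin{theorem}\label{estimate}
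There is a constant $C$, depending only on $n$, such that
$$\dim H^k(\Gamma(\ell);S^{N+n}H)\leq C\,N^{n-2}I_\ell$$
for all $k<2n-3$, all $N\geq1$ and all $\ell=p^r$.
\end{theorem}
\begin{proof}
Apply the exact functor $\Gr_w$ to (\ref{descent}). The complex $K/\Gamma(\ell)$ has $O(I_\ell)$ simplices. By Lemma~\ref{stratum}, the rows $q\neq n$ have total dimension $O(N^{n-2}I_\ell)$. The maps $\alpha_G$ give a chain map to the row $q=n$ from the cochain complex of $K/\Gamma(\ell)$ with local coefficients $G\mapsto S^{N+n}H_1(G;\Q)$. Its kernel and cokernel also have dimension $O(N^{n-2}I_\ell)$. That cochain complex computes $H^*(\Gamma(\ell);S^{N+n}H)$. Therefore
$$\dim H^k(\Gamma(\ell);S^{N+n}H)\leq\dim\Gr_wH^{k+n}(D;\F)+O(N^{n-2}I_\ell).$$
If $k<2n-3$ then $k+n<d$, and Proposition~\ref{upper} applies.
\end{proof}

\section{The Betti numbers of congruence subgroups}
The dimension of $S^{N+n}H$ has order $N^{n-1}$, so Theorem~\ref{estimate} saves a factor of $N$ over the trivial bound. To turn this into a statement about trivial coefficients we use Iwasawa algebras, as in \cite{CE,BLLS}.

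\begin{definition}\hspace{1em}
\begin{enumerate}
\item Let $\Pi_r=\ker(\SL_n(\Z_p)\to\SL_n(\Z/p^r))$, which is the closure of the image of $\Gamma(p^r)$. Let $\Pi=\Pi_1$.
\item Let $\Lambda=\Z_p[[\Pi]]$, and let $\widehat C=\Lambda\otimes_{\Z\Gamma(p)}C_*(K)$. This is a bounded complex of finitely generated free $\Lambda$-modules.
\end{enumerate}
\end{definition}

The rings $\Lambda$ and $\mathbb F_p[[\Pi]]$ are Noetherian local domains of finite global dimension. In particular they have skew fields of fractions, so their modules have ranks.

\begin{prop}[Harris \cite{Har}; see {\cite[Theorem 2.1]{BLLS}}]\label{harris}
Let $A$ be $\Z_p$ or $\mathbb F_p$, and let $L$ be a finitely generated $A[[\Pi]]$-module. Then its coinvariants satisfy
$$\rk_AL_{\Pi_r}=[\Pi:\Pi_r]\bigl(\rk_{A[[\Pi]]}L+O(p^{-r})\bigr).$$
\end{prop}

We now prove the main result.

\begin{theorem}\label{main}
Let $n\geq2$, and let $M$ be a finite dimensional algebraic representation of $\GL_n$ over $\Q$, for example the trivial one. Then, as $\ell\to\infty$ through all positive integers,
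$$\frac{\dim H_k(\Gamma(\ell);M)}{I_\ell}\longrightarrow\begin{cases}|\chi_n|\dim M&k=2n-3,\\0&k\neq2n-3.\end{cases}$$
Moreover, $H_k(\widehat C)$ is a torsion $\Lambda$-module for $k\neq2n-3$.
\end{theorem}
\begin{proof}
Put $\beta_k=\rk_\Lambda H_k(\widehat C)/I_p$. Let $L\subset M\otimes\Q_p$ be a $\Pi$-stable lattice. Tensoring with $L$, with the diagonal action, is exact and takes $\Lambda$ to a free module of rank $\dim M$. Every finitely generated $\Lambda$-module has a finite free resolution, so this operation multiplies all ranks by $\dim M$. Thus $\widehat C\otimes L$ is a free complex whose $k$th homology has rank $I_p\beta_k\dim M$. Its $\Pi_r$-coinvariants compute $H_*(\Gamma(p^r);L)$. Applying Proposition~\ref{harris} to the cokernels of its differentials gives
\begin{equation}\label{tower}
\frac{\dim H_k(\Gamma(p^r);M)}{I_{p^r}}=\beta_k\dim M+O(p^{-r}),
\end{equation}
with a constant that may depend on $M$.

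Let $k<2n-3$. Take $M=(S^{N+n}H)^*$, so that $H_k(\Gamma(p^r);M)$ is dual to the group in Theorem~\ref{estimate}. Letting $r\to\infty$ gives
$$\binom{N+2n-1}{n-1}\beta_k\leq CN^{n-2}.$$
Letting $N\to\infty$ now gives $\beta_k=0$. Also $\beta_k=0$ for $k>2n-3=\dim K$. Since $\sum_k(-1)^k\beta_k=\chi_n$, we conclude that $\beta_{2n-3}=-\chi_n=|\chi_n|$.

It remains to allow all $\ell$. L\"uck's approximation theorem \cite{Luck} says that, for a matrix over the integral group ring of a group, the normalized ranks in a sequence of finite quotients converge, provided that each nontrivial element dies in only finitely many of the quotients. (The kernels need not be nested; see \cite{ES}.) Take a finite type free resolution of $\Z$ over $\Out(F_n)$, tensor it with a lattice in $M$, and push its differentials to $\Z[\GL_n(\Z)]$. The theorem shows that our sequence converges, and (\ref{tower}) identifies the limit.
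\end{proof}

\section{Comparison with hairy graph homology}
Fix $m\geq n$, and let $\mathcal P_s=S^s(H^*\otimes\Q^m)$ be the space of homogeneous polynomials of degree $s$ on $n\times m$ matrices. Its dimension has order $s^{nm-1}$. Everything below holds equally for the dual representation, since the inverse transpose is an automorphism of $\Pi$.

\begin{prop}[Conant, Kassabov and Vogtmann \cite{CKV}]
For $n\geq2$, the part of the first homology of the hairy Lie graph complex with rank $n$ and $s$ hairs labeled by $\Q^m$ is isomorphic to $H^{2n-3}(\Out(F_n);\mathcal P_s)$.
\end{prop}

To pass from large level to large $s$ we reduce polynomials modulo $p$, a device used by Marshall \cite{Mar} for $\SL_2$.

\begin{lemma}\label{kernel}
If $a\in\Lambda$ is nonzero, then its kernel on $\mathcal P_s\otimes\Q_p$ has dimension $O(s^{nm-2})$.
\end{lemma}
\begin{proof}
Dividing by a power of $p$, we may assume that the image $\bar a\in\mathbb F_p[[\Pi]]$ is nonzero. Let $x_0$ be the $n\times m$ matrix $(\mathrm{Id}\,|\,0)$. Let $\Omega$ be the set of matrices $x=x_0+pz$ with $z$ integral and $x_{11}=1$. The group $\Pi$ acts on $\Omega$ by $x\mapsto gx/(gx)_{11}$. The polynomials which take integral values on $\Omega$ form a $\Pi$-stable lattice $L\subset\mathcal P_s\otimes\Q_p$. Since $(gx)_{11}\equiv1\pmod p$, restriction embeds $L/pL$ equivariantly in the $\mathbb F_p$-valued functions on $\Omega$.

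Choose $r$ with $p^{r-2}\leq s<p^{r-1}$. An element of $L$ is a $\Z_p$-linear combination of products of binomial coefficients $\binom{z_{ij}}{b}$ with $b\leq s$. By Lucas's theorem, its value modulo $p$ depends only on $z$ modulo $p^{r-1}$. So $L/pL$ embeds in the functions on the reduction $\Omega_r$ of $\Omega$ modulo $p^r$. This set has $p^{(r-1)(nm-1)}=O(s^{nm-1})$ elements.

The group $\Pi/\Pi_r$ acts freely on $\Omega_r$. Indeed, the first $n$ columns of $x$ form an invertible matrix, so an element fixing $x$ is a scalar $\lambda$. We have $\lambda^n=1$ and $\lambda\equiv1\pmod p$, and $p\nmid n$, so $\lambda=1$. By Proposition~\ref{harris}, the kernel of $\bar a$ on the regular representation of $\Pi/\Pi_r$ has relative dimension $O(p^{-r})=O(1/s)$. Thus its kernel on $L/pL$ has dimension $O(s^{nm-2})$, and this bounds the kernel of $a$.
\end{proof}

\begin{lemma}\label{involution}
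There is exactly one conjugacy class of finite order elements $\sigma\in\Out(F_n)$ acting on $H$ by $-1$. The centralizer of $\sigma$ has Euler characteristic
$$\eta_n=\frac{(1-n)^{n-1}}{2^n\,(n+1)!}.$$
\end{lemma}
\begin{proof}
Inverting all the generators gives one such element. Any such $\sigma$ has order two and is realized by an involution of a graph. The quotient graph has trivial rational $H_1$, so it is a tree. Hence the preimage $Z$ of $\langle\sigma\rangle$ in $\Aut(F_n)$ is the fundamental group of a tree of groups of order at most two. It is therefore a free product of copies of $\Z/2$, and by Euler characteristic there are $n+1$ of them. The subgroup $F_n$ is the only torsion-free subgroup of index two in $Z$. So the pair $(Z,F_n)$ is unique up to isomorphism, and $\sigma$ is unique up to conjugacy.

The normalizer of $Z$ in $\Aut(F_n)$ is $\Aut(Z)$. So the centralizer of $\sigma$ maps onto $\Out(Z)$ with kernel $\langle\sigma\rangle$. By \cite{JMM}, the subgroup of $\Out(Z)$ preserving the conjugacy class of each factor has Euler characteristic $\chi(Z)^{n-1}=((1-n)/2)^{n-1}$. This subgroup has index $(n+1)!$.
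\end{proof}

\begin{theorem}\label{hairy}
Fix $m\geq n\geq2$. If $k\neq2n-3$, then $\dim H^k(\Out(F_n);\mathcal P_s)=O(s^{nm-2})$. In the top degree,
$$\dim H^{2n-3}(\Out(F_n);\mathcal P_s)=\left(|\chi_n|+(-1)^{n+s}\frac{(n-1)^{n-1}}{2^n\,(n+1)!}\right)\binom{s+nm-1}{nm-1}+O(s^{nm-2}).$$
\end{theorem}
\begin{proof}
The group $H^k(\Out(F_n);\mathcal P_s)$ injects into $H^k(\Gamma(p);\mathcal P_s)$. Over $\Q_p$, the latter is computed by $\operatorname{Hom}_\Lambda(\widehat C,\mathcal P_s\otimes\Q_p)$. Let $\rho_k$ be the rank of the differential $\partial_k$ of $\widehat C$. By Theorem~\ref{main}, $\rho_k+\rho_{k+1}=\rk\widehat C_k$ for $k\neq2n-3$.

Row and column reduce $\partial_k$ over the skew field of fractions, and clear denominators. This gives matrices $A_1,A_2$ over $\Lambda$ such that $A_1\partial_kA_2$ is diagonal with $\rho_k$ nonzero entries. By Lemma~\ref{kernel}, the map induced by $\partial_k$ has rank at least $\rho_k\dim\mathcal P_s-O(s^{nm-2})$. The first claim follows.

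The fixed sets of finite subgroups in $K$ are contractible \cite{KV}, so Brown's formula \cite{Bro} applies:
$$\sum_k(-1)^k\dim H^k(\Out(F_n);\mathcal P_s)=\sum_{[\sigma]}\chi(C(\sigma))\operatorname{tr}(\sigma\,|\,\mathcal P_s).$$
The sum is over the finitely many conjugacy classes of elements of finite order, and $C(\sigma)$ is the centralizer. The traces have generating function $\det(1-t\sigma\,|\,H^*)^{-m}$. Unless $\sigma$ acts by $\pm1$, its poles have order at most $(n-1)m$, so the trace is $O(s^{nm-2})$. By Lemma~\ref{involution}, the right side is $(\chi_n+(-1)^s\eta_n)\dim\mathcal P_s+O(s^{nm-2})$. Since $2n-3$ is odd, the second claim follows from the first.
\end{proof}

{\bf Example:} For $n=2$ the leading coefficient is $\frac1{12}$ when $s$ is even and $0$ when $s$ is odd, in agreement with the computation by modular forms in \cite{CKV}. For $n=3$ it is $0$ when $s$ is even and $\frac1{24}$ when $s$ is odd. For $n=4$ the corresponding values are $\frac{121}{2880}$ and $\frac1{72}$.

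\end{document}
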